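# Strongly exponential lower bounds for monotone circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a monotone Boolean function of $N$ variables, computable in polynomial time, whose monotone circuits have size $2^{\Omega(N)}$. This is optimal up to the constant in the exponent. Earlier bounds for explicit functions had exponent at most about $\sqrt N$. The same proof shows that the clique function on $\nu$-vertex graphs has monotone complexity $2^{\Theta(\nu)}$. It also gives constant-width CNFs of linear size whose cutting planes refutations have length $2^{\Omega(N)}$. Finally, polynomial-size circuits for clique need $2\log\nu-2\log\log\nu-O(1)$ negations.

## 1. Introduction

Logarithms are binary, and gates have fan-in at most two. We write $\mathrm{CLIQUE}_\nu$ for the function deciding whether a $\nu$-vertex graph has a clique of size $\lfloor \nu/2\rfloor$.

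### Previous results

Razborov [Raz] proved the first superpolynomial lower bound for monotone circuits. Exponential bounds followed in work of Andreev, Alon and Boppana [AB], and Harnik and Raz [HR].

For functions of $N$ variables in NP, Cavalar, Kumar and Rossman [CKR] reached $2^{N^{1/2-o(1)}}$, and the exponent $1/2$ has not been exceeded. For functions in P, a bound of $2^{N^{1/3-o(1)}}$ is known [dRV]. Rao [Rao] recently proved $2^{\Omega(\sqrt\nu)}$ for perfect matching on $\nu$ vertices, which gives the same bound for $\mathrm{CLIQUE}_\nu$. Pitassi and Robere [PR] obtained $2^{\Omega(N)}$ for monotone *formulas*. For circuits such a bound has been a long-standing open problem, even for functions in NP; see [CFMSY] for a recent account.

For circuits with few NOT gates, Andrades [And], improving on Amano and Maruoka [AM], showed that polynomial-size circuits for $\mathrm{CLIQUE}_\nu$ need $(\frac12-o(1))\log\nu$ negations. He reports an independent bound of $(1-o(1))\log\nu$ by Kardeş and announces $(2-o(1))\log \nu$. For a single-output monotone function in P, the best bound is $\log N-(4+\epsilon)\log\log N$ [Neg].

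### New results

A *monotone real circuit* may use any nondecreasing function $\mathbb R^2\to\mathbb R$ as a gate. Monotone Boolean circuits are a special case.

**Theorem 1.** There is an explicit monotone function of $N$ variables that is in P, has a monotone span program of size $N$ over $\mathbb F_2$, and requires monotone real circuits of size $2^{\Omega(N)}$.

**Theorem 2.** The monotone circuit complexity of $\mathrm{CLIQUE}_\nu$, Boolean or real, is $2^{\Theta(\nu)}$.

**Theorem 3.** There are explicit unsatisfiable CNFs of constant width, with $N$ variables and $O(N)$ clauses, whose cutting planes refutations have length $2^{\Omega(N)}$. This holds even for semantic cutting planes with unrestricted coefficients.

For comparison, the interpolation and lifting bounds of [Pud, GGKS] have the form $2^{S^{c}}$, where $S$ is the size of the formula and $c<1$.

**Theorem 4.** There are constants $c,c'>0$ such that the following hold for all large $\nu,N$ and all integers $t\ge0$.

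1. Circuits for $\mathrm{CLIQUE}_\nu$ with at most $t$ NOT gates have size at least $2^{c\nu/2^{t/2}}/\nu^{c'}$. In particular, polynomial size requires $t\ge 2\log\nu-2\log\log\nu-O(1)$.
2. There is a monotone function $F_{N,t}$ of $N$ variables, computable in polynomial time uniformly in $t$, whose circuits with at most $t$ NOT gates have size at least $2^{cN/2^t}/N^{c'}$. This is superpolynomial whenever $t\le\log N-\log\log N-\omega(1)$.

By Fischer's theorem [Fis], a superpolynomial bound for $\mathrm{CLIQUE}_\nu$ with $2\log\nu$ negations would imply $\mathrm P\ne\mathrm{NP}$.

### The method

We compose a Tseitin search problem with a gadget of constant size. The known lifting theorems for circuits need gadgets of polynomial size. The disperser property on which they rely fails for very small gadgets [BK], so we argue differently.

The composed problem contains many copies of a base communication game, one for each "table" $M$. We show, gate by gate, that the part of the base game handled by a gate has a cheap protocol for almost every $M$. Combining the protocols for the two inputs of a gate doubles both the cost and the fraction of exceptional tables. Two lemmas undo these losses.

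- A nonnegative decomposition (Lemma 7) places a typical input inside a subcube of small codimension that the gate handles. Such a subcube is either very hard or very easy (Lemma 6). The doubled protocol rules out "very hard", and this resets the cost.
- A hypercontractive inequality (Lemma 9) lets the players move to a resampled table on which their inputs are typical. This resets the fraction of exceptional tables.

Each gate costs only a $2^{-n}$ fraction of each player's inputs, where $n$ is the number of edges of the Tseitin graph.

Several ingredients come from earlier work. Triangle-dags are from [GGKS], and the passage from search problems to monotone functions follows [GP, GKRS]. Lemma 6 combines Grigoriev's pseudo-expectation [Gri] with a spectral bound in the style of [She]. Discarding a few inputs at each gate goes back to [Raz]. Spread distributions are central to [ALWZ], and Lemma 7 is in the spirit of [GLMWZ].

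Apart from textbook facts, we use only explicit expanders and Bonami's inequality [OD, Ch. 9]. The latter says that for $F:\mathbb F_2^k\to\mathbb R$ and $r\ge2$,
$$\|F\|_r^2\le\sum_{\chi\in\mathbb F_2^k}(r-1)^{|\chi|}\widehat F(\chi)^2,\tag{1}$$
where $|\chi|$ is Hamming weight. All norms and densities refer to uniform probability measures.

## 2. The search problem

### The graph and the constants

Let $\Gamma=(V,E)$ be a $d$-regular graph with $m$ vertices and $n=dm/2$ edges such that
$$|\delta(W)|\ge|W|\qquad\text{whenever } W\subseteq V,\ |W|\le m/2.\tag{2}$$
Here $\delta(W)$ is the set of edges leaving $W$. The Ramanujan graphs of [LPS] with $d=14$ satisfy (2). They are constructible in polynomial time, and consecutive sizes in the family have bounded ratio.

Fix the constants
$$b=64d,\qquad g=2b+1,\qquad \varepsilon=\frac1{4dg},\qquad r=4g+24,$$
and then a power of two $K$ such that
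$$K\ge 2^{g+2+8/\varepsilon}\qquad\text{and}\qquad K\ge 2r^{gr/2}.\tag{3}$$
Throughout, $n$ is sufficiently large in terms of these constants. Put
$$\mu=2^{-n},\qquad\theta=2^{-4n}.$$

### The base game

Let $G=\mathbb F_2^g$ and define $q:G\to\mathbb F_2$ by
$$q(a_0,\dots,a_{2b})=a_0+\sum_{i=1}^b a_ia_{b+i}.$$
Fix charges $c_v\in\mathbb F_2$ with $\sum_{v\in V}c_v=1$. An assignment $z\in G^E$ *violates* $v$ if $\sum_{e\ni v}q(z_e)\ne c_v$. Every $z$ violates some vertex, because each edge occurs in exactly two of these sums.

In the *base game*, Alice has $s\in G^E$, Bob has $t\in G^E$, and they must output a vertex violated by $s+t$. For $\Pi\subseteq G^E\times G^E$, let $\mathrm{cc}(\Pi)$ be the least depth of a deterministic protocol tree, with leaves labelled by vertices, that is correct on every pair in $\Pi$.

A proposed answer can be checked with $dg+1$ bits. Running one protocol, checking its answer, and running a second protocol if necessary gives
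$$\mathrm{cc}(\Pi\cup\Pi')\le \mathrm{cc}(\Pi)+\mathrm{cc}(\Pi')+dg+1.\tag{4}$$

### The gadget

Let $\Omega=[K^K]\times[K]$, an array of *cells*. A *row* is a set $\{i\}\times[K]$. A *transversal* is a set containing exactly one cell from each row. Define
$$\mathcal X=\{(I,u): I\text{ a row},\ u\in G^I\},\qquad \mathcal Y=\{(J,u'): J\text{ a transversal},\ u'\in G^J\}.$$
A row $I$ and a transversal $J$ meet in exactly one cell $\omega$. Set
$$(I,u)\star(J,u')=u_\omega+u'_\omega\in G.$$

Let $X=\mathcal X^E$ and $Y=\mathcal Y^E$, and define $x\star y\in G^E$ coordinatewise. The *lifted problem* is to find a vertex violated by $x\star y$.

A *triangle* is a set of the form $\{(x,y)\in X\times Y:\alpha(x)>\beta(y)\}$, where $\alpha,\beta$ are real-valued functions. A *triangle-dag* of length $L$ is a sequence of triangles $\Delta_1,\dots,\Delta_L$ with $\Delta_L=X\times Y$, in which each $\Delta_i$ is of one of two kinds:

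- a *leaf*: some fixed vertex is violated by $x\star y$ for all $(x,y)\in\Delta_i$;
- an *inner node*: $\Delta_i\subseteq\Delta_j\cup\Delta_k$ for some $j,k<i$.

**Theorem 5.** Every triangle-dag has length greater than $2^n/100$.

We prove this in Sections 3–5 and deduce Theorems 1–4 in Section 6.

### Tables and views

Let $\Lambda=E\times\Omega$. From now on, $I\subseteq\Lambda$ denotes a choice of one row for each edge, and $J\subseteq\Lambda$ a choice of one transversal for each edge. Random $I$ and $J$ are uniform and independent. Elements of $X$ are pairs $(I,u)$ with $u\in G^I$, and similarly for $Y$.

A *table* is an element $P\in G^\Lambda$. Its *views* are the elements $(I,P_I)\in X$ and $(J,P_J)\in Y$. A random view of a uniformly random table is uniform in $X$, respectively $Y$. The *weights* of $A\subseteq X$ and $B\subseteq Y$ at $P$ are
$$\overline A(P)=\Pr_I[(I,P_I)\in A],\qquad \overline B(P)=\Pr_J[(J,P_J)\in B].$$

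For $s\in G^E$, let $P+s$ be the table obtained by adding $s_e$ to every cell of $\{e\}\times\Omega$, for each $e$. For any table $M$,
$$x\in X\text{ a view of }M+s,\quad y\in Y\text{ a view of }M+t\quad\Longrightarrow\quad x\star y=s+t.\tag{5}$$

A random set $R$ is *$\rho$-spread* if $\Pr[S\subseteq R]\le\rho^{|S|}$ for every set $S$. A random transversal is $1/K$-spread. So is a random row: it has $K$ cells, and it contains a given nonempty set with probability at most $K^{-K}$. By independence across edges, $I$ and $J$ are $1/K$-spread. Summing over the ways to split $S$ between $I$ and $J$ shows that $I\cup J$ is $2/K$-spread.

## 3. A dichotomy for the base game

For $C\subseteq E$, let $U(C)$ be the union of the components of $(V,E\setminus C)$ that have at most $m/2$ vertices. The boundary of each such component lies in $C$, and each edge lies in at most two boundaries. So (2) gives
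$$|U(C)|\le2|C|.\tag{6}$$
Define the *subcube*
$$\mathcal Q(C,s,t)=\{(s',t'): s'_C=s_C,\ t'_C=t_C\}.$$

**Lemma 6.**

(a) If $|C|\le2\varepsilon n$ and $s+t$ violates no vertex of $U(C)$, then $\mathrm{cc}(\mathcal Q(C,s,t))>30n$.

(b) If $S,T\subseteq G^E$ both have density at least $3/4$, then $\mathrm{cc}(S\times T)>30n$.

*Proof.* For $W\subseteq V$ put
$$\sigma_W(z)=\prod_{v\in W}(-1)^{c_v+\sum_{e\ni v}q(z_e)}=\pm\prod_{e\in\delta(W)}(-1)^{q(z_e)}.$$
Let $k=\lfloor m/3\rfloor$ and $\Psi=\sum_{|W|\le k}\sigma_W$. The function $(-1)^q$ has mean zero, and each of its Fourier coefficients is $0$ or $\pm2^{-b}$. We also use the following identity, valid on any finite $\mathbb F_2$-vector space:
$$\mathbb E_{s',t'}\big[1_S(s')1_T(t')F(s'+t')\big]=\sum_\chi\widehat{1_S}(\chi)\widehat{1_T}(\chi)\widehat F(\chi).\tag{7}$$
By Cauchy–Schwarz and Parseval, its absolute value is at most $\max_\chi|\widehat F(\chi)|$.

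*Rectangles with a common answer.* Let $\mathcal Q$ be a subcube with $|C|\le2\varepsilon n=m/(4g)$, so that $k-|C|\ge m/4$. Expectations over $\mathcal Q$ evaluate $\Psi$ and $\sigma_W$ at $s'+t'$. Let $R\subseteq\mathcal Q$ be a rectangle on which a fixed vertex $v$ is always violated. On $R$ we have $\sigma_{W\cup\{v\}}=-\sigma_W$ whenever $v\notin W$. Hence, on $R$,
$$\Psi=\sum_{|W|=k,\ v\notin W}\sigma_W.$$
Each $W$ in this sum has $|\delta(W)\setminus C|\ge m/4$ by (2). Applying (7) on $G^{E\setminus C}$ to each term gives
$$\big|\mathbb E_{\mathcal Q}[1_R\Psi]\big|\le2^m2^{-bm/4}=2^{m-32n}.$$
A protocol of depth $h$ that is correct on a rectangle $\Pi\subseteq\mathcal Q$ partitions $\Pi$ into at most $2^h$ such rectangles. Since $m\le n$, it suffices in each part to show that $\mathbb E_{\mathcal Q}[1_\Pi\Psi]\ge3/16$.

(a) Take $\Pi=\mathcal Q=\mathcal Q(C,s,t)$, and let $|W|\le k$. If $\delta(W)\not\subseteq C$, then $\mathbb E_{\mathcal Q}\sigma_W=0$. Otherwise $W$ is a union of components of $(V,E\setminus C)$, so $W\subseteq U(C)$. In that case $\sigma_W$ is constant on $\mathcal Q$, with value $\sigma_W(s+t)=1$. The set $W=\emptyset$ is of this second kind, so $\mathbb E_{\mathcal Q}\Psi\ge1$.

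(b) Take $C=\emptyset$ and $\Pi=S\times T$. Every character occurring in $\sigma_W$ is nontrivial on exactly the edges of $\delta(W)$. Since $\Gamma$ is connected, distinct sets of size at most $k$ have distinct boundaries. Therefore $\widehat\Psi(0)=1$ and $|\widehat\Psi(\chi)|\le1/2$ for $\chi\ne0$. Let $p\ge9/16$ be the density of $\Pi$. Then (7) gives $\mathbb E[1_\Pi\Psi]\ge p-\sqrt p/2\ge3/16$. ∎

## 4. Stability and resampling

Lemmas 7 and 8 are stated for $X$. They hold for $Y$ with the same proofs, because a random transversal, like a random row, contains any given cell with probability at most $1/K$.

**Lemma 7 (nonnegative decomposition).** Let $A\subseteq X$ and $\gamma=2^{-4/\varepsilon}$. There are functions $a_C:G^\Lambda\to[0,\infty)$, indexed by $C\subseteq E$, such that:

1. $\overline A=\sum_Ca_C$;
2. $\|a_C\|_2\le\gamma^{|C|}\|1_A\|_2$;
3. $a_C(P)\le\overline A(P+s)$ for every $P$ and every $s\in G^E$ with $s_C=0$.

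*Proof.* First consider a single edge. For $\psi:\mathcal X\to[0,\infty)$, a row $R$, and $P\in G^\Omega$, let $\psi_R(P)=\psi(R,P_R)$. Define $\mathsf T\psi=\mathbb E_R\psi_R$. The operator $\mathsf T$ is linear and order-preserving, and $\|\mathsf T\psi\|_2\le\|\psi\|_2$.

The coefficient $\widehat{\psi_R}(\chi)$ vanishes unless $R$ contains every cell on which $\chi$ is nontrivial. For $\chi\neq0$, Cauchy–Schwarz therefore gives
$$\widehat{\mathsf T\psi}(\chi)^2\le K^{-1}\,\mathbb E_R\widehat{\psi_R}(\chi)^2.$$
Summing over $\chi\ne0$, we obtain $\operatorname{Var}(\mathsf T\psi)\le\|\psi\|_2^2/K$.

Define two nonlinear operators by
$$\mathsf T^0\psi(P)=\min_{a\in G}\mathsf T\psi(P+a),\qquad \mathsf T^1\psi=\mathsf T\psi-\mathsf T^0\psi,$$
where $P+a$ adds $a$ to every cell. Both functions lie between $0$ and $\mathsf T\psi$. In particular $\|\mathsf T^0\psi\|_2\le\|\psi\|_2$. Moreover, by (3),
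$$\|\mathsf T^1\psi\|_2^2\le\sum_{a\in G}\mathbb E_P\big(\mathsf T\psi(P)-\mathsf T\psi(P+a)\big)^2\le4|G|\operatorname{Var}(\mathsf T\psi)\le\gamma^2\|\psi\|_2^2.$$

Now number the edges $1,\dots,n$ and put $f_0^C=F_0=1_A$. Obtain $f^C_e$ from $f^C_{e-1}$ by applying an operator in coordinate $e$, with all other coordinates held fixed: use $\mathsf T^1$ if $e\in C$ and $\mathsf T^0$ otherwise. Obtain $F_e$ from $F_{e-1}$ in the same way using $\mathsf T$. Both $f_e^C$ and $F_e$ are functions of $(P_1,\dots,P_e,x_{e+1},\dots,x_n)$, and $F_n=\overline A$. Set $a_C=f_n^C$.

The function $f_e^C$ depends on $C$ only through $C\cap[e]$. Since $\mathsf T^0\psi+\mathsf T^1\psi=\mathsf T\psi$ and $\mathsf T$ is linear, induction gives $\sum_{C\subseteq[e]}f_e^C=F_e$. This proves item 1.

For item 2, apply the single-edge bounds on squared norms for each setting of the other coordinates, and average.

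For item 3, suppose $s_C=0$. We claim that
$$f_e^C(P_{\le e},x_{>e})\le F_e((P+s)_{\le e},x_{>e}).$$
If $e\notin C$, then $\mathsf T^0\psi(P_e)\le\mathsf T\psi(P_e+s_e)$. If $e\in C$, then $\mathsf T^1\psi(P_e)\le\mathsf T\psi(P_e)=\mathsf T\psi(P_e+s_e)$. In both cases the claim for $e$ follows from the claim for $e-1$, because $\mathsf T$ preserves order. ∎

Call a table $P$ **$A$-stable** if there is a set $C\subseteq E$ with $|C|\le\varepsilon n$ such that
$$\overline A(P+s)\ge2\theta\qquad\text{for all } s\in G^E\text{ with }s_C=0.$$
We call such a $C$ a *core*. An $A$-stable table is $A'$-stable for every $A'\supseteq A$.

Put $\operatorname{err}_A=\sum_{|C|>\varepsilon n}a_C$. Item 2 of Lemma 7 gives
$$\|\operatorname{err}_A\|_2\le2^n\gamma^{\varepsilon n}\|1_A\|_2=2^{-3n}\|1_A\|_2.\tag{8}$$
If $P$ is not $A$-stable, item 3 gives $a_C(P)<2\theta$ whenever $|C|\le\varepsilon n$. So by item 1,
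$$P\text{ not }A\text{-stable}\quad\Longrightarrow\quad\overline A(P)\le2^{1-3n}+\operatorname{err}_A(P).\tag{9}$$

**Lemma 8 (pruning).** Let $X'\subseteq X$ and $\alpha:X\to\mathbb R$. For $x\in X'$ put
$$A_x=\{x'\in X':\alpha(x')\ge\alpha(x)\}.$$
Call $x=(I,u)\in X'$ *safe* if a uniformly random table $P$ with $P_I=u$ is $A_x$-stable with probability at least $1-\mu$. Then at most $\mu|X|$ elements of $X'$ are unsafe.

*Proof.* List $X'$ in nonincreasing order of $\alpha$. Let $\ell=\lceil\log|X|\rceil+1=O(n)$. For each $0\le j<\ell$, cut the list into consecutive *blocks* of length $2^j$, the last possibly shorter. Every prefix of the list is a disjoint union of at most $\ell$ blocks, and every element lies in at most $\ell$ blocks.

Put $\operatorname{err}=(\sum_D\operatorname{err}_D^2)^{1/2}$, where the sum is over all blocks $D$. By (8),
$$\mathbb E\operatorname{err}\le\|\operatorname{err}\|_2\le\sqrt\ell\,2^{-3n}.$$

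Fix $P$. Let $Z$ be the longest prefix, possibly empty, such that $P$ is not $Z$-stable. If $P$ is not $A_x$-stable, then $x\in Z$, because $A_x$ contains the prefix ending at $x$. Also, $P$ is not $D$-stable for any block $D\subseteq Z$. Hence (9) gives
$$\overline Z(P)\le\ell\big(2^{1-3n}+\operatorname{err}(P)\big).$$

Now let $P$ be uniform and let $x$ be a random view of $P$. Averaging over $P$,
$$\Pr[x\in X'\text{ and }P\text{ is not }A_x\text{-stable}]\le\ell(2+\sqrt\ell)2^{-3n}\le\mu^2.$$
Here $x$ is uniform in $X$, and given $x=(I,u)$, the table $P$ is uniform subject to $P_I=u$. Markov's inequality completes the proof. ∎

**Lemma 9 (resampling).** Let $\Lambda'$ be a finite set, and let $\mathcal E\subseteq G^{\Lambda'}$ have density $p$. Let $R\subseteq\Lambda'$ be $2/K$-spread, and let $P\in G^{\Lambda'}$ be uniform and independent of $R$. Let $\varphi(R,P)$ be the probability that a uniformly random $P'$ with $P'_R=P_R$ lies in $\mathcal E$. Then
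$$\mathbb E\,\varphi(R,P)^r\le p^{r/2}.$$

*Proof.* Assume $p>0$ and let $f=1_{\mathcal E}/\sqrt p$, so that $\sum_\chi\widehat f(\chi)^2=1$. Let $S(\chi)\subseteq\Lambda'$ be the set of cells on which $\chi$ is nontrivial. Then $|\chi|\le g|S(\chi)|$.

For fixed $R$, the function $f_R=\varphi(R,\cdot)/\sqrt p$ is the part of the Fourier expansion of $f$ with $S(\chi)\subseteq R$. By (1), followed by Jensen's inequality with weights $\widehat f(\chi)^2$,
$$\|f_R\|_r^r\le\Big(\sum_\chi\widehat f(\chi)^2\,r^{g|S(\chi)|}\,1[S(\chi)\subseteq R]\Big)^{r/2}\le\sum_\chi\widehat f(\chi)^2\,r^{gr|S(\chi)|/2}\,1[S(\chi)\subseteq R].$$
By spreadness and (3), the expectation over $R$ is at most
$$\sum_\chi\widehat f(\chi)^2\big(2r^{gr/2}/K\big)^{|S(\chi)|}\le1.\qquad∎$$

## 5. Proof of Theorem 5

For $\Delta\subseteq X\times Y$ and a table $M$, let $H(\Delta,M)$ be the set of pairs $(s,t)$ for which there is a rectangle $A\times B\subseteq\Delta$ with
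$$\overline A(M+s)\ge\theta\qquad\text{and}\qquad\overline B(M+t)\ge\theta.$$
Call $\Delta$ **easy** if
$$\Pr_M\big[\mathrm{cc}(H(\Delta,M))>14n\big]\le\mu.$$
Subsets of easy sets are easy. Every leaf $\Delta$ is easy: by (5), its vertex is a correct answer on all of $H(\Delta,M)$, for every $M$.

**Proposition 10.** Let $\Delta,\Delta',\Delta''$ be triangles with $\Delta\subseteq\Delta'\cup\Delta''$. Let $X'\subseteq X$ and $Y'\subseteq Y$, and suppose that
$$D'=\Delta'\cap(X'\times Y')\qquad\text{and}\qquad D''=\Delta''\cap(X'\times Y')$$
are easy. Then there are $X^*\subseteq X'$ and $Y^*\subseteq Y'$, with $|X'\setminus X^*|\le\mu|X|$ and $|Y'\setminus Y^*|\le\mu|Y|$, such that $D=\Delta\cap(X^*\times Y^*)$ is easy.

*Proof.* Write $\Delta=\{\alpha(x)>\beta(y)\}$. For $x\in X'$ and $y\in Y'$ put
$$A_x=\{x'\in X':\alpha(x')\ge\alpha(x)\},\qquad B_y=\{y'\in Y':\beta(y')\le\beta(y)\}.$$
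Let $X^*$ and $Y^*$ be the sets of safe elements given by Lemma 8 for $(X',\alpha)$ and $(Y',-\beta)$. They satisfy the required size bounds.

Let $\mathcal E$ be the set of tables $M'$ such that $\mathrm{cc}(H(D',M'))>14n$ or $\mathrm{cc}(H(D'',M'))>14n$. Its density is at most $2\mu$. Call a table $M'$ *useful* for $(s,t,x,y)$ if
$$M'\notin\mathcal E,\qquad M'+s\text{ is }A_x\text{-stable},\qquad M'+t\text{ is }B_y\text{-stable}.$$

**Step 1: a useful table locates a violated vertex.** Suppose that $(x,y)\in D$ and that $M'$ is useful for $(s,t,x,y)$. Let $C$ be the union of a core for $M'+s$ and a core for $M'+t$. We show that $s+t$ violates a vertex of $U(C)$.

Since $\alpha(x)>\beta(y)$, we have $A_x\times B_y\subseteq\Delta\cap(X'\times Y')\subseteq D'\cup D''$. Take any $(s',t')\in\mathcal Q(C,s,t)$. By stability, $A_x$ has weight at least $2\theta$ at $M'+s'$, and $B_y$ has weight at least $2\theta$ at $M'+t'$.

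Write $\Delta'=\{\alpha'>\beta'\}$. Let $\lambda$ be a median of $\alpha'$ on a random view of $M'+s'$ conditioned to lie in $A_x$. Then both
$$A^+=A_x\cap\{\alpha'\ge\lambda\}\qquad\text{and}\qquad A^-=A_x\cap\{\alpha'\le\lambda\}$$
have weight at least $\theta$ at $M'+s'$. At least one of
$$B^-=B_y\cap\{\beta'<\lambda\}\qquad\text{and}\qquad B^+=B_y\cap\{\beta'\ge\lambda\}$$
has weight at least $\theta$ at $M'+t'$. The rectangle $A^+\times B^-$ lies in $D'$. The rectangle $A^-\times B^+$ is disjoint from $D'$, so it lies in $D''$. Therefore
$$\mathcal Q(C,s,t)\subseteq H(D',M')\cup H(D'',M').$$
Since $M'\notin\mathcal E$, (4) gives $\mathrm{cc}(\mathcal Q(C,s,t))\le28n+dg+1\le30n$. By Lemma 6(a), $s+t$ violates a vertex of $U(C)$.

**Step 2: resampling produces useful tables.** Fix $s,t$. Choose $M,I,J$ independently and uniformly, and set
$$x=(I,(M+s)_I),\qquad y=(J,(M+t)_J).$$
Choose $r$ tables independently, each uniform subject to agreeing with $M$ on $I\cup J$. Say that this experiment *fails* if $x\in X^*$, $y\in Y^*$, and none of the $r$ tables is useful for $(s,t,x,y)$. We show that
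$$\Pr[\text{failure}]\le3^r(2\mu)^{r/2}.\tag{10}$$

Given $M,I,J$, let $M'$ be one resampled table, and define:

- $\varphi_0$, the probability that $M'\in\mathcal E$;
- $\varphi_1$, the probability that $M'+s$ is not $A_x$-stable, with $\varphi_1=0$ if $x\notin X^*$;
- $\varphi_2$, the probability that $M'+t$ is not $B_y$-stable, with $\varphi_2=0$ if $y\notin Y^*$.

The failure probability is at most
$$\mathbb E(\varphi_0+\varphi_1+\varphi_2)^r\le3^{r-1}\big(\mathbb E\varphi_0^r+\mathbb E\varphi_1^r+\mathbb E\varphi_2^r\big).$$
Lemma 9 with $R=I\cup J$ gives $\mathbb E\varphi_0^r\le(2\mu)^{r/2}$.

For $\varphi_1$, condition on a value $x=(I,u)\in X^*$. The restriction of $M+s$ to $\Lambda'=\Lambda\setminus I$ is then uniform. It is independent of $J\setminus I$, which is $1/K$-spread. Because $x$ is safe, the completions of $u$ that are not $A_x$-stable have density at most $\mu$ in $G^{\Lambda'}$. Lemma 9 with $R=J\setminus I$ gives $\mathbb E[\varphi_1^r\mid x]\le\mu^{r/2}$. Hence $\mathbb E\varphi_1^r\le\mu^{r/2}$.

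Conditioning on $y$ instead gives $\mathbb E\varphi_2^r\le\mu^{r/2}$ in the same way. This proves (10).

**Step 3: fixing advice that works for all inputs.** Let $\kappa=2^{5n}$. Given $M$, generate random *advice* as follows. Choose $I^1,\dots,I^\kappa$ and $J^1,\dots,J^\kappa$ independently and uniformly. For each pair $(i,j)$, choose $r$ independent tables, each uniform subject to agreeing with $M$ on $I^i\cup J^j$. Write
$$x^i(s)=(I^i,(M+s)_{I^i}),\qquad y^j(t)=(J^j,(M+t)_{J^j}).$$

When $\overline{X^*}(M+s)\ge\theta$, let $\mathrm{Top}(s)$ be the smallest set of the form $X^*\cap\{\alpha\ge\lambda\}$ with weight at least $\theta$ at $M+s$. When $\overline{Y^*}(M+t)\ge\theta$, let $\mathrm{Bot}(t)$ be the smallest set of the form $Y^*\cap\{\beta\le\lambda\}$ with weight at least $\theta$ at $M+t$.

Call the advice *good* if the following two conditions hold.

(i) Whenever $\mathrm{Top}(s)$ is defined, it contains some $x^i(s)$. Whenever $\mathrm{Bot}(t)$ is defined, it contains some $y^j(t)$.

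(ii) For all $s,t,i,j$ with $x^i(s)\in X^*$ and $y^j(t)\in Y^*$, one of the $r$ tables attached to $(i,j)$ is useful for $(s,t,x^i(s),y^j(t))$.

Let $M$ be uniform. Condition (i) fails with probability at most
$$2\cdot2^{gn}(1-\theta)^\kappa\le2^{gn+1}\exp(-2^n)\le\mu/2.$$
By (10) and $r/2=2g+12$, condition (ii) fails with probability at most
$$2^{2gn}\cdot2^{10n}\cdot3^r(2\mu)^{r/2}=3^r2^{r/2}2^{-2n}\le\mu/2.$$
So good advice exists for all but a $\mu$ fraction of tables $M$.

**Step 4: the protocol.** Fix such an $M$ and good advice for it. These do not depend on $(s,t)$, so they can be built into the protocol. On input $(s,t)\in H(D,M)$ the players proceed as follows.

1. Alice sends an index $i$ maximizing $\alpha(x^i(s))$ subject to $x^i(s)\in X^*$. Bob sends an index $j$ minimizing $\beta(y^j(t))$ subject to $y^j(t)\in Y^*$. Put $x=x^i(s)$, known to Alice, and $y=y^j(t)$, known to Bob.
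2. For each of the $r$ tables $M'$ attached to $(i,j)$, Alice says whether $M'+s$ is $A_x$-stable, and Bob says whether $M'+t$ is $B_y$-stable. They select the first useful table.
3. Each player sends a core for that table. Let $C$ be the union of the two cores.
4. Alice sends $s_e$ for every edge $e$ incident with $U(C)$. Bob announces a violated vertex of $U(C)$.

To check correctness, let $A\times B\subseteq D$ witness that $(s,t)\in H(D,M)$. Then $\mathrm{Top}(s)$ and $\mathrm{Bot}(t)$ are defined. By minimality, $\alpha\ge\min_A\alpha$ on $\mathrm{Top}(s)$ and $\beta\le\max_B\beta$ on $\mathrm{Bot}(t)$. By (i), the indices $i,j$ exist and
$$\alpha(x)\ge\min_A\alpha>\max_B\beta\ge\beta(y).$$
Thus $(x,y)\in D$. By (ii), a useful table exists. By Step 1, Bob finds a violated vertex.

By (6), $|U(C)|\le4\varepsilon n$. The number of bits sent is therefore at most
$$10n+2r+2n+4\varepsilon n\cdot dg+\lceil\log m\rceil=13n+O(\log n)\le14n.$$
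Hence $D$ is easy. ∎

*Proof of Theorem 5.* Suppose that $\Delta_1,\dots,\Delta_L$ is a triangle-dag with $L\le2^n/100$. We construct sets $X=X_0\supseteq X_1\supseteq\cdots$ and $Y=Y_0\supseteq Y_1\supseteq\cdots$ such that each $\Delta_i\cap(X_i\times Y_i)$ is easy. At a leaf we remove nothing. At an inner node we apply Proposition 10 with $X'=X_{i-1}$ and $Y'=Y_{i-1}$. Its hypothesis holds because subsets of easy sets are easy.

At the end, $X_L\times Y_L$ is easy, and both $X_L$ and $Y_L$ have density at least $1-L\mu\ge0.99$. Put
$$S_M=\{s:\overline{X_L}(M+s)\ge1/2\},\qquad T_M=\{t:\overline{Y_L}(M+t)\ge1/2\}.$$
By Markov's inequality, $\Pr_{M,s}[s\notin S_M]\le0.02$. By Markov's inequality again, $S_M$ has density below $3/4$ with probability at most $0.08$. The same holds for $T_M$.

Since $S_M\times T_M\subseteq H(X_L\times Y_L,M)$, Lemma 6(b) shows that $\mathrm{cc}(H(X_L\times Y_L,M))>30n$ with probability at least $0.84$. This contradicts the easiness of $X_L\times Y_L$. ∎

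## 6. Consequences

Let $Q=|\mathcal X|$. This is an absolute constant and a power of two. Identify $\mathcal X$ with $[Q]$, and write $E(v)$ for the set of edges at $v$. For $y\in Y$ and $e\in E$, define $\tau^y_e:[Q]\to\mathbb F_2$ by
$$\tau^y_e(a)=q(a\star y_e).$$

### Proof of Theorem 1

Introduce a Boolean variable $w_{v,\xi}$ for each $v\in V$ and $\xi\in[Q]^{E(v)}$. There are $N=mQ^d=\Theta(n)$ variables. We define two monotone functions of them.

Let $\mathrm{SAT}(w)=1$ if there is $x\in[Q]^E$ such that $w_{v,\,x|_{E(v)}}=1$ for all $v$.

Let $\mathrm{LIN}(w)=1$ if the following system over $\mathbb F_2$ has a solution in which $p_{v,\xi}=0$ whenever $w_{v,\xi}=0$:
$$\sum_\xi p_{v,\xi}=1\quad(v\in V),\qquad\sum_{\xi:\,\xi_e=a}p_{u,\xi}=\sum_{\xi:\,\xi_e=a}p_{v,\xi}\quad(e=uv\in E,\ a\in[Q]).$$

A witness $x$ for $\mathrm{SAT}$ gives a solution of this system, so $\mathrm{SAT}\le\mathrm{LIN}$. Gaussian elimination computes $\mathrm{LIN}$ in polynomial time. Moreover, $\mathrm{LIN}$ asks whether a fixed vector lies in the span of the columns selected by $w$. This is a monotone span program of size $N$.

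**Claim.** A monotone real circuit computing any Boolean $f$ with $\mathrm{SAT}\le f\le\mathrm{LIN}$ has more than $2^n/100$ nodes.

For $x\in X$, let $w^x_{v,\xi}=1$ exactly when $\xi=x|_{E(v)}$. Then $\mathrm{SAT}(w^x)=1$.

For $y\in Y$, let $w^y_{v,\xi}=1$ exactly when $\sum_{e\ni v}\tau_e^y(\xi_e)=c_v$. Then $\mathrm{LIN}(w^y)=0$, because a solution $p$ would give
$$1=\sum_vc_v=\sum_{v,\xi}p_{v,\xi}\sum_{e\ni v}\tau^y_e(\xi_e)=\sum_{e,a}\tau^y_e(a)\sum_{v\in e}\ \sum_{\xi:\,\xi_e=a}p_{v,\xi}=0.$$

Order the nodes of the circuit topologically, ending at the output. If node $i$ computes $f_i$, put
$$\Delta_i=\{(x,y):f_i(w^x)>f_i(w^y)\}.$$
The output gives $X\times Y$. A gate with inputs $j,k$ satisfies $\Delta_i\subseteq\Delta_j\cup\Delta_k$, since it is nondecreasing. For an input variable $w_{v,\xi}$, every $(x,y)\in\Delta_i$ has $x\star y$ violating $v$. A constant gives the empty triangle. So these sets form a triangle-dag, and Theorem 5 proves the claim.

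Theorem 1 follows with $f=\mathrm{LIN}$. Other input lengths are handled by adding dummy variables, since the available graph sizes have bounded ratios. ∎

### Proof of Theorem 2

We prove a slightly more general reduction, which is also needed for Theorem 4.

**Lemma 11.** If $\nu\ge4\ell N$, then the OR of $\ell^2$ copies of $\mathrm{SAT}$ on disjoint sets of variables is obtained from $\mathrm{CLIQUE}_\nu$ by substituting variables and constants for edges.

*Proof.* Denote the inputs of the copies by $w^{j,j'}$, for $j,j'\in[\ell]$. Take the $2\ell N$ vertices $(\sigma,j,v,\xi)$, with $\sigma\in\{1,2\}$ and $j\in[\ell]$. Define adjacency as follows.

- Vertices $(\sigma,j,v,\xi)$ and $(\sigma,j',v',\xi')$ are adjacent if $j=j'$, $v\neq v'$, and $\xi,\xi'$ agree on $E(v)\cap E(v')$.
- Vertices $(1,j,v,\xi)$ and $(2,j',v',\xi')$ are adjacent if $v\ne v'$, or if $(v,\xi)=(v',\xi')$ and $w^{j,j'}_{v,\xi}=1$.

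A clique contains at most one vertex for each pair $(\sigma,v)$. A clique of size $2m$ therefore amounts to a pair $(j,j')$ together with a witness that $\mathrm{SAT}(w^{j,j'})=1$.

Add $\lfloor\nu/2\rfloor-2m$ vertices adjacent to each other and to all existing vertices. Then add isolated vertices until there are $\nu$ in total. ∎

Taking $\ell=1$ and $N=\Theta(\nu)$, the Claim gives the lower bound $2^{\Omega(\nu)}$. The obvious DNF gives the upper bound $2^{O(\nu)}$. ∎

### Proof of Theorem 3

For each edge $e$, take $\log Q$ variables encoding a pointer $x_e\in[Q]$ and $Q$ variables encoding a function $\tau_e:[Q]\to\mathbb F_2$. For each vertex $v$, express the constraint
$$\sum_{e\ni v}\tau_e(x_e)=c_v$$
by one clause for each violating choice of the $d$ pointers and the $d$ bits they point to. The resulting CNF is unsatisfiable. It has width $d(\log Q+1)$, and it has $\Theta(n)$ variables and clauses.

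A semantic cutting planes refutation is a sequence of linear inequalities ending in $0\ge1$. Each inequality either expresses a clause or follows over $\{0,1\}$ from at most two earlier ones.

To each line associate the set of $(x,y)\in X\times Y$ such that the assignment $(x,\tau^y)$ falsifies it. This set is a triangle, because the linear form is a function of $x$ plus a function of $y$. Clauses and identically true lines give leaves. Inferences give inner nodes, and the last line gives $X\times Y$. By Theorem 5, the refutation has more than $2^n/100$ lines. ∎

### Proof of Theorem 4

The next lemma uses the boundary cover of Amano and Maruoka [AM] and the telescoping and amplification steps of Andrades [And]. The minimax theorem replaces the symmetry used in [And].

**Lemma 12.** Let $f$ be a nonconstant monotone function of $k\ge2$ variables with monotone circuit complexity $S_0$. Let $F$ be the OR of $p\ge2^{t+2}$ copies of $f$ on disjoint sets of variables. If $F$ has a circuit of size $S$ with at most $t$ NOT gates, then
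$$S_0\le S\cdot(2^tk)^{O(1)}.$$

*Proof.* Put $a=2^{t+1}$ and $\eta=1/(2a)$. Order the NOT gates topologically, and list their input nodes in that order, followed by the output node. For the $j$-th listed node, replace the first $j-1$ NOT gates by constants in every possible way. This produces fewer than $a$ functions $f_i$ in total, each with a monotone circuit of size at most $S$.

Suppose $z\le z'$, $F(z)=0$ and $F(z')=1$. Consider the first listed node whose values on $z$ and $z'$ differ. All earlier NOT gates take the same values on both inputs, so some $f_i$ has $f_i(z)=0$ and $f_i(z')=1$. As every $f_i$ is monotone,
$$\sum_i\big(f_i(z')-f_i(z)\big)\ge1.\tag{11}$$

We claim that for all distributions $\mathcal D_1$ on $f^{-1}(1)$ and $\mathcal D_0$ on $f^{-1}(0)$, some monotone circuit $h$ of size at most $S$ satisfies
$$\mathbb E_{\mathcal D_1}h-\mathbb E_{\mathcal D_0}h>\eta.$$
Suppose not. Draw $u^*\sim\mathcal D_1$ and $u_1,\dots,u_p\sim\mathcal D_0$ independently. Define inputs to $F$ by
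$$z_j=(u_1,\dots,u_{j-1},0,\dots,0)\quad(j\le p+1),\qquad z'_j=(u_1,\dots,u_{j-1},u^*,0,\dots,0)\quad(j\le p).$$
Conditioning on $u_1,\dots,u_{j-1}$ shows that $\mathbb Ef_i(z_j')\le\mathbb Ef_i(z_{j+1})+\eta$. Apply (11) to each pair $z_j\le z_j'$ and telescope:
$$p\le\sum_i\sum_{j=1}^p\mathbb E\big[f_i(z'_j)-f_i(z_j)\big]<a(1+p\eta)=a+p/2\le p.$$
This contradiction proves the claim.

By the minimax theorem, there is a distribution on monotone circuits $h$ of size at most $S$ such that $\mathbb E_hh(u)-\mathbb E_hh(u')\ge\eta$ for all $u\in f^{-1}(1)$ and $u'\in f^{-1}(0)$. By Hoeffding's inequality, some sample of $O(k/\eta^2)$ circuits approximates $\mathbb E_hh(u)$ to within $\eta/3$ for all $2^k$ inputs $u$. A threshold of these circuits computes $f$. Threshold functions have monotone circuits of polynomial size, so the lemma follows. ∎

For part 1 of Theorem 4, take $\ell=\lceil2^{t/2+1}\rceil$ and an instance of $\mathrm{SAT}$ with $\Theta(\nu/\ell)$ variables, at most $\nu/(4\ell)$. Combine Lemma 11, Lemma 12 and the Claim.

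For part 2, let $F_{N,t}$ be the OR of $2^{t+2}$ copies of the function of Theorem 1, each on $\lfloor N/2^{t+2}\rfloor$ variables, and apply Lemma 12.

If $\nu/2^{t/2}$ or $N/2^t$ is below the constant needed for these constructions, the stated bound is trivial. ∎

## 7. Remarks

The constants in the exponents are extremely small, and we have not tried to optimize them. The proof uses the communication dichotomy of Lemma 6, which is stronger than a resolution width lower bound. It therefore does not give a constant-gadget lifting theorem for every formula of linear width. It also leaves open whether perfect matching on $\nu$ vertices requires monotone circuits of size $2^{\Omega(\nu)}$.
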